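\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Act}{\operatorname{Act}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Hilb}{\mathbf{Hilb}}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\mcal}{\mathcal}
\newcommand{\ve}{\varepsilon}

\title{Generic uniqueness for free products of group categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Ocneanu's uniqueness theorem holds generically for a large class of non-amenable groups, including all free products of amenable groups: one cocycle conjugacy class of actions on the hyperfinite $\mathrm{II}_1$ factor is comeager. In particular, generic compositions of two finite group subfactors are all isomorphic.
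\end{abstract}

\maketitle

\section{Introduction}

A rigid C*-tensor category usually enters operator algebras through a realization by bimodules over a factor, and the hyperfinite $\mathrm{II}_1$ factor $R$ is the case of greatest interest.
In the presence of amenability, such realizations are unique.
For the category $\Hilb(\Gamma)$ of finite dimensional $\Gamma$-graded Hilbert spaces, this is the theorem of Connes, Jones and Ocneanu that any two outer actions of an amenable group on $R$ are cocycle conjugate (\cite{C1,J1,O}).
For standard invariants of subfactors, it is Popa's classification theorem (\cite{P1}).

Without amenability, the known results point the other way.
Jones showed that uniqueness fails for every non-amenable group (\cite{J2}).
Among the Bisch--Haagerup subfactors $R^H\subset R\rtimes K$ of index $6$ (\cite{BH}) there are continuous families with a single standard invariant (\cite{BNP}), and even families that cannot be classified by countable structures (\cite{BV}).
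Recently Bisch and Nicoara found continuous families with Temperley--Lieb--Jones standard invariant (\cite{BN}).
Popa has conjectured that no non-amenable standard invariant of a subfactor of $R$ determines the subfactor (\cite[Conjecture 6.3.3]{P2}).

The most common non-amenable standard invariants are the free products of Bisch and Jones (\cite{BJ}), whose annular representations were described by Ghosh, Jones and Reddy (\cite{GJR}).
They are common in a precise sense.
Two hyperfinite subfactors can be composed along any automorphism $\theta$ of the middle factor, and Vaes proved that the composition is free for a comeager set of $\theta$ (\cite{V}).
Thus the standard invariant of a generic composition is known.
It is natural to ask how many subfactors this comeager set contains.

In this note we show that for group categories the answer is \emph{one}.
To state the result, let $\Act(\Gamma)$ be the Polish space of actions of a countable group $\Gamma$ on $R$.
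An action $\alpha$ has \emph{approximately inner flip} if the flip of $R\otimes R$ is a limit of inner automorphisms given by asymptotically $\alpha\otimes\alpha$-invariant unitaries.
It is \emph{universal} if every action of $\Gamma$ on $R$ admits asymptotically central and asymptotically equivariant embeddings into $\alpha$.
Our hypothesis on $\Gamma$ is \emph{approximate treeability} (Definition \ref{def:at}).
It holds for free products of amenable groups, surface groups, limit groups, free-by-cyclic groups and fundamental groups of finite volume hyperbolic $3$-manifolds.

\begin{thm}\label{main}
Let $\Gamma$ be an approximately treeable countable group.
Then the universal actions of $\Gamma$ on $R$ with approximately inner flip form a single cocycle conjugacy class.
This class is a dense $G_\delta$ subset of $\Act(\Gamma)$, and its members are outer.
\end{thm}

For subfactors this has the following consequence.

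\begin{thm}\label{subf}
Let $\rho$ and $\sigma$ be outer actions on $R$ of non-trivial finite groups $H$ and $K$.
For $\theta$ in a dense $G_\delta$ subset of $\Aut(R)$, the subfactors
\[
R^{\rho(H)}\subset R\rtimes_{\theta\sigma\theta^{-1}}K
\]
are all isomorphic.
They are isomorphic to the subfactor $R^{\gamma(H)}\subset R\rtimes_\gamma K$, where $\gamma$ is the infinite tensor product action of $H*K$ in which every finite permutation representation occurs infinitely often.
\end{thm}

The standard invariant here is non-amenable as soon as $|H||K|\ge 6$.
It therefore has a canonical hyperfinite model, and all its other realizations by such compositions together form a meager set.
To our knowledge, no generic uniqueness theorem was known for a non-amenable standard invariant.
We also prove a version for free products of amenable group categories with arbitrary associators (Proposition \ref{kernels}).

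We remark on the limits of these results.
Cocycle conjugacy cannot be replaced by conjugacy, already for $\Gamma=\Z$ (\cite{KLP}).
Some hypothesis on $\Gamma$ is needed in Theorem \ref{main} (Remark \ref{T}).
Finally, the proof uses tensor products of actions, which have no counterpart for categories with non-invertible simple objects.
We do not know whether, for example, the generic composition of the $A_3$ and $A_4$ subfactors is unique.

The closest earlier results concern measure preserving actions of free groups, where the generic action is unique up to arbitrarily small uniform perturbations (\cite{BBM,BHI}).
Our proof also relies on two known devices.
The first is the absorption argument of McDuff and Connes, in the form developed in \cite{TW,Sz,SW}.
The second is Epstein's co-induction from a subequivalence relation (\cite{E}).
The main new step is the density of approximately inner flips, Proposition \ref{dense}.

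The paper is arranged as follows.
The preliminaries collect what we need about $R$ and about treeings.
In the third section we show, for any countable group, that there is at most one class of universal actions with approximately inner flip.
In the fourth section we prove the density statement and deduce Theorem \ref{main}.
We end with examples, which include the proof of Theorem \ref{subf}.

\section{Preliminaries}

\subsection{Actions on the hyperfinite factor}

Throughout, $\Gamma$ is a countable group.
Von Neumann algebras carry a faithful normal tracial state and, except for ultrapowers, have separable predual.
Embeddings are unital and trace preserving, actions are trace preserving, and $\otimes$ is the von Neumann tensor product.
Limits of elements are taken in $\|\cdot\|_2$.

The group $\Aut(R)$ is Polish for pointwise convergence, and $\Act(\Gamma)$ is a closed subset of $\Aut(R)^\Gamma$.
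We fix a countable $\|\cdot\|_2$-dense subset $D$ of the unit ball of $R$.
The sets
\[
\mcal U(\alpha;S,F,\ve)=\{\beta\in\Act(\Gamma):\|\beta_s(x)-\alpha_s(x)\|_2<\ve\text{ for }s\in S,\ x\in F\},
\]
with $S\subset\Gamma$ and $F\subset D$ finite, form a neighborhood basis at $\alpha$.

Two actions $\alpha$ and $\beta$ are \emph{cocycle conjugate}, written $\alpha\simeq\beta$, if there are an isomorphism $\varphi$ and unitaries $u_g$ with
\[
\varphi\alpha_g\varphi^{-1}=\Ad(u_g)\beta_g,\qquad u_{gh}=u_g\beta_g(u_h).
\]
An action is \emph{outer} if $\alpha_g$ is outer for all $g\ne e$.
A \emph{$G$-kernel} is an injective homomorphism $G\to\Out(R)$.
It has an obstruction in $H^3(G,\mathbb T)$, which is multiplicative under tensor products and is inverted by passing to the opposite algebra.

We use the following facts.
\begin{enumerate}
\item[(R1)] Every injective $\mathrm{II}_1$ factor is isomorphic to $R$ (\cite{C2}).
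\item[(R2)] If $\iota,\iota'$ are embeddings of $R$ into a $\mathrm{II}_1$ factor, there are unitaries $u_n$ with $u_n\iota(x)u_n^*\to\iota'(x)$ for all $x$. This holds because any two embeddings of a matrix algebra are unitarily conjugate. In particular, the inner automorphisms are dense in $\Aut(R)$.
\item[(R3)] Any two outer actions of a finite group on $R$ are conjugate, and every cocycle for such an action is a coboundary (\cite{J1}).
\item[(R4)] Let $G$ be countable and amenable. Any two outer actions of $G$ on $R$ are cocycle conjugate. Two $G$-kernels with the same obstruction are conjugate, and a $G$-kernel with trivial obstruction lifts to an action (\cite{O}).
\end{enumerate}
The last two facts are needed only in the final section.

\begin{lem}\label{move}
Let $P\cong R$ and let $\iota:R\to P$ be an embedding.
There are isomorphisms $\theta_n:P\to R$ with $\theta_n^{-1}(x)\to\iota(x)$ for all $x\in R$.
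In particular, for any $\alpha,\delta\in\Act(\Gamma)$, the action $\alpha$ is a limit of conjugates of $\alpha\otimes\delta$.
\end{lem}

\begin{proof}
Fix an isomorphism $\theta:P\to R$.
By (R2) there are unitaries with $u_n\theta^{-1}(x)u_n^*\to\iota(x)$, and we put $\theta_n=\theta\circ\Ad(u_n^*)$.
For any action $\beta$ on $P$ we then have
\begin{equation}\label{eq:move}
\|\theta_n\beta_g\theta_n^{-1}(x)-\alpha_g(x)\|_2\longrightarrow\|\beta_g\iota(x)-\iota\alpha_g(x)\|_2 .
\end{equation}
For the last statement, take $\beta=\alpha\otimes\delta$ and $\iota(x)=x\otimes1$.
\end{proof}

\begin{lem}\label{enlarge}
Every action of $\Gamma$ on an injective algebra $B$ extends to an action on a factor $P\supset B$ with $P\cong R$.
\end{lem}

\begin{proof}
Replacing $B$ by $B\otimes R$, we may assume that $B\neq\mathbb C$.
Let $P=B^{\otimes\Z}\rtimes\Z$ be the crossed product by the shift, with $B$ as the tensor factor at $0$.
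The diagonal action of $\Gamma$ commutes with the shift, so it extends to $P$.
The shift is mixing, so the center of $P$ lies in $L(\Z)$.
It is scalar because no non-zero power of the shift is trivial.
Since $P$ is injective, (R1) applies.
\end{proof}

\subsection{Treeings}

Let $\Gamma\curvearrowright(Y,\mu)$ be a free measure preserving action on a standard probability space.
We discard null sets without comment.
A Borel subequivalence relation $\mcal S$ of the orbit relation is \emph{treeable} if its classes are the connected components of an acyclic Borel graph on $Y$.
For $g\in\Gamma$ we write
\[
Y(g)=\{y\in Y:(gy,y)\in\mcal S\}.
\]

\begin{defn}\label{def:at}
The group $\Gamma$ is \emph{approximately treeable} if for every finite $S\subset\Gamma$ and every $\eta>0$ there are a free probability measure preserving action $\Gamma\curvearrowright(Y,\mu)$ and a treeable subrelation $\mcal S$ of its orbit relation with $\mu(Y(s))>1-\eta$ for all $s\in S$.
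\end{defn}

We borrow the name from Gaboriau and Tucker-Drob, and use only the formulation just given.
Every treeable group satisfies it.

Let $\F$ be the free group with basis $(t_g)_{g\in\Gamma}$, and let $q:\F\to\Gamma$ send $t_g$ to $g$.
Given an acyclic graph for $\mcal S$, orient its edges in a Borel way, and label an edge oriented from $y$ to $gy$ by $t_g$.
The element $g$ is unique, since the action is free.
Multiplying the labels along the unique path between two points, with inverses for edges traversed backwards, gives a Borel map $\ell:\mcal S\to\F$ with
\begin{equation}\label{eq:ell}
\ell(z,y)\,\ell(y,x)=\ell(z,x),\qquad q(\ell(gy,y))=g .
\end{equation}
This map is all that we will use about treeings.

\begin{lem}\label{fba}
If $\Gamma$ has a free normal subgroup $\Lambda$ such that $Q=\Gamma/\Lambda$ is amenable, then $\Gamma$ is approximately treeable.
\end{lem}

\begin{proof}
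Take free probability measure preserving actions $\Gamma\curvearrowright Y_1$ and $Q\curvearrowright X$, and let $\Gamma$ act diagonally on $Y=Y_1\times X$.
The orbit relation of $Q$ is hyperfinite (\cite{OW}).
So it has a subrelation $\mcal E$ with finite classes such that $\{x:(sx,x)\in\mcal E\}$ has measure greater than $1-\eta$ for all $s\in S$.
Let $\mcal S$ consist of the pairs $(g(y,x),(y,x))$ with $(gx,x)\in\mcal E$.

Choose a Borel transversal $X_0$ of $\mcal E$.
Choose also a Borel map $r:X\to\Gamma$, equal to $e$ on $X_0$, such that $r(x)x$ is the point of $X_0$ in the class of $x$.
On $Y_1\times X_0$ take the Schreier graph of a basis of $\Lambda$, and join every other point $(y,x)$ to $r(x)(y,x)$.
This graph is acyclic, and its edges lie in $\mcal S$.
If $(gx,x)\in\mcal E$, then $r(gx)\,g\,r(x)^{-1}$ fixes $r(x)x$, and hence lies in $\Lambda$.
Thus the components of the graph are the classes of $\mcal S$.
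\end{proof}

The hypothesis of Lemma \ref{fba} passes from a finite index subgroup to the whole group, by intersecting the finitely many conjugates of $\Lambda$.
It holds for a countable free product of amenable groups, since the kernel of the map onto their direct sum is free.
It holds for surface groups and for their extensions by $\Z$, since the commutator subgroup of a surface group is free.
Hence it holds for the fundamental group of a finite volume hyperbolic $3$-manifold, which is virtually fibered (\cite{A,W}).
Limit groups are free-by-nilpotent by \cite{Ko}.

\section{Flips and universal actions}

In this section it is convenient to allow arbitrary families $\beta=(\beta_g)_{g\in\Gamma}\in\Aut(R)^\Gamma$, which need not be actions.

\begin{defn}
Let $\beta\in\Aut(R)^\Gamma$.
\begin{enumerate}
\item We say that $\beta$ has \emph{approximately inner flip} if there are unitaries $v_n\in R\otimes R$ such that, for all $x,y\in R$ and $g\in\Gamma$,
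\[
v_n(x\otimes y)v_n^*\to y\otimes x,\qquad(\beta_g\otimes\beta_g)(v_n)-v_n\to0 .
\]
\item For $\delta\in\Act(\Gamma)$ we write $\delta\prec\beta$ if there are embeddings $\psi_n:R\to R$ such that, for all $a,x\in R$ and $g\in\Gamma$,
\[
[\psi_n(a),x]\to0,\qquad\beta_g\psi_n(a)-\psi_n\delta_g(a)\to0 .
\]
We say that $\beta$ is \emph{universal} if $\delta\prec\beta$ for every $\delta\in\Act(\Gamma)$.
\end{enumerate}
\end{defn}

For finite sets $S\subset\Gamma$ and $F\subset D$ and for $\ve>0$, let $\mcal F(S,F,\ve)$ be the set of families $\beta$ for which some unitary $v\in R\otimes R$ satisfies
\[
\|v(x\otimes y)v^*-y\otimes x\|_2<\ve,\qquad\|(\beta_s\otimes\beta_s)(v)-v\|_2<\ve\qquad(x,y\in F,\ s\in S).
\]
These sets are open, and $\beta$ has approximately inner flip if and only if it lies in all of them.

\begin{lem}\label{basic}
\begin{enumerate}
\item Having approximately inner flip and being universal are invariant under conjugation, and depend only on the classes of the $\beta_g$ in $\Out(R)$.
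\item For fixed $\beta$, the set $\{\delta:\delta\prec\beta\}$ is closed in $\Act(\Gamma)$.
\item Each of the two properties defines a $G_\delta$ subset of $\Aut(R)^\Gamma$.
\item If $\beta$ is universal, then $\beta_g$ is outer for every $g\neq e$.
\item The universal actions are dense in $\Act(\Gamma)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Invariance under conjugation is clear.
For any unitary $u\in R$, the $v_n$ asymptotically commute with $u\otimes u$, since this element is fixed by the flip.
The $\psi_n(a)$ asymptotically commute with $u$.
So we may replace $\beta_g$ by $\Ad(u)\beta_g$ in both definitions.

(2) We have $\delta\prec\beta$ if and only if, for all finite $S\subset\Gamma$ and $F\subset D$ and all $\ve>0$, some embedding $\psi$ satisfies
\begin{equation}\label{eq:prec}
\|[\psi(a),x]\|_2<\ve,\qquad\|\beta_s\psi(a)-\psi\delta_s(a)\|_2<\ve\qquad(a,x\in F,\ s\in S).
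\end{equation}
Embeddings are isometric for $\|\cdot\|_2$.
So an embedding that works for $\ve/2$ and some $\delta'\in\mcal U(\delta;S,F,\ve/2)$ works for $\ve$ and $\delta$.

(3) For the flip, use the sets $\mcal F(S,F,1/n)$.
For universality, fix a dense sequence $(\delta_k)$ in $\Act(\Gamma)$.
By (2), $\beta$ is universal if and only if $\delta_k\prec\beta$ for all $k$.
For fixed $\delta,S,F,\ve$, the existence of $\psi$ as in \eqref{eq:prec} is an open condition on $\beta$.

(4) If $\beta_g$ is inner and $\delta\prec\beta$, then
$\|\delta_g(a)-a\|_2=\lim_n\|\beta_g\psi_n(a)-\psi_n(a)\|_2=0$ for all $a$.
Taking for $\delta$ the Bernoulli shift on $R^{\otimes\Gamma}$ gives $g=e$.

(5) Let $\delta_\infty$ be an infinite tensor product in which each $\delta_k$ occurs infinitely often.
For any $\alpha$, the inclusions of these tensor factors show that $\delta_k\prec\alpha\otimes\delta_\infty$.
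Thus $\alpha\otimes\delta_\infty$ is universal, and Lemma \ref{move} applies.
\end{proof}

The next proposition is the usual absorption argument (compare \cite{TW,Sz,SW}).
We include the proof because we need it for families that are not actions.

\begin{prop}\label{absorb}
Let $\beta\in\Aut(R)^\Gamma$, and let $\delta\prec\beta$ be an action with approximately inner flip.
Then there are an isomorphism $\varphi:R\to R\otimes R$ and unitaries $u_g$ such that
\[
\varphi\beta_g\varphi^{-1}=\Ad(u_g)(\beta_g\otimes\delta_g)\qquad(g\in\Gamma).
\]
If $\beta$ is an action, then $\beta\simeq\beta\otimes\delta$.
\end{prop}

\begin{proof}
Write $\gamma_g=\beta_g\otimes\delta_g$.
We first claim that, given finite sets $F\subset R$, $F'\subset R\otimes R$ and $S\subset\Gamma$, and given $\ve>0$, there is a unitary $z\in R\otimes R$ with
\begin{equation}\label{eq:z}
\|[z,x\otimes1]\|_2<\ve,\qquad\operatorname{dist}_2(z^*yz,R\otimes1)<\ve,\qquad\|\gamma_s(z)-z\|_2<\ve
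\end{equation}
for all $x\in F$, $y\in F'$ and $s\in S$.

Let $(v_m)$ and $(\psi_n)$ be the sequences provided by the hypotheses.
For fixed $v\in R\otimes R$, approximation by finite sums of elementary tensors gives
\[
[(\psi_n\otimes\id)(v),x\otimes1]\to0,\qquad
\gamma_s(\psi_n\otimes\id)(v)-(\psi_n\otimes\id)(\delta_s\otimes\delta_s)(v)\to0 .
\]
Thus $z=(\psi_n\otimes\id)(v_m)$ satisfies the first and third inequalities, if we take $m$ large and then $n$ large.
For the second, it suffices to consider elementary tensors $y=x\otimes a$.
We have
\[
\|z^*(x\otimes a)z-x\psi_n(a)\otimes1\|_2\le\|a\|\,\|[z,x\otimes1]\|_2+\|x\|\,\|v_m^*(1\otimes a)v_m-a\otimes1\|_2 ,
\]
which is small for the same choices. This proves the claim.

Now fix $\|\cdot\|_2$-dense sequences $(x_k)$ in $R$ and $(y_k)$ in $R\otimes R$, and enumerate $\Gamma$ as $(g_k)$.
We construct unitaries $Z_n=z_1\cdots z_n$, with $Z_0=1$, and elements $a_{n,k}\in R$ for $k\le n$.
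At step $n$, choose $z_n$ as in \eqref{eq:z} for $\ve=2^{-n}$ and
\[
F=\{x_k:k\le n\}\cup\{a_{m,k}:k\le m<n\},\quad
F'=\{Z_{n-1}^*y_kZ_{n-1}:k\le n\},\quad S=\{g_k:k\le n\}.
\]
Then choose $a_{n,k}$ with $\|Z_n^*y_kZ_n-a_{n,k}\otimes1\|_2<2^{-n}$.

The limit $\varphi(x)=\lim_nZ_n(x\otimes1)Z_n^*$ exists for each $x_k$, hence for all $x\in R$, and $\varphi$ is an embedding.
By the choice of the later unitaries,
\[
\|\varphi(a_{n,k})-Z_n(a_{n,k}\otimes1)Z_n^*\|_2\le2^{-n}.
\]
So $\|\varphi(a_{n,k})-y_k\|_2<2^{1-n}$, and $\varphi$ is onto.

Finally,
\[
\|Z_n\gamma_g(Z_n^*)-Z_{n-1}\gamma_g(Z_{n-1}^*)\|_2=\|\gamma_g(z_n)-z_n\|_2
\]
is summable, so $u_g=\lim_nZ_n\gamma_g(Z_n^*)$ exists and is unitary.
Passing to the limit in
\[
Z_n(\beta_g(x)\otimes1)Z_n^*=\Ad\big(Z_n\gamma_g(Z_n^*)\big)\,\gamma_g\big(Z_n(x\otimes1)Z_n^*\big)
\]
gives $\varphi\beta_g=\Ad(u_g)\gamma_g\varphi$.
If $\beta$ is an action, then $u$ is a limit of coboundaries for $\gamma$, and hence a cocycle.
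\end{proof}

Let $\mcal G(\Gamma)\subset\Act(\Gamma)$ denote the set of universal actions with approximately inner flip.

\begin{cor}\label{unique}
For any countable group, $\mcal G(\Gamma)$ is a $G_\delta$ set of outer actions, and is either empty or a single cocycle conjugacy class.
If every $\mcal F(S,F,\ve)\cap\Act(\Gamma)$ is dense in $\Act(\Gamma)$, then so is $\mcal G(\Gamma)$.
\end{cor}

\begin{proof}
If $\alpha,\beta\in\mcal G(\Gamma)$, two applications of Proposition \ref{absorb} give $\alpha\simeq\alpha\otimes\beta\simeq\beta$.
The remaining statements follow from Lemma \ref{basic} and the Baire category theorem.
\end{proof}

\section{Generic actions of approximately treeable groups}

In this section $\Gamma$ is approximately treeable.
It remains to perturb an arbitrary action so that the flip becomes nearly inner.
This would be immediate if the action were close to an inner one, but there is no evident way to make approximately implementing unitaries satisfy the relations of $\Gamma$.
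We therefore use a treeing twice.
The first use produces unitaries that implement the action and satisfy the relations approximately.
The second places any such system of unitaries inside an exact action.

\subsection{Approximate implementation}

\begin{lem}\label{implement}
Let $\alpha\in\Act(\Gamma)$, let $S\subset\Gamma$ and $F\subset D$ be finite, and let $\ve>0$.
There are a factor $P\cong R$, an embedding $\iota:R\to P$ and unitaries $(w_g)_{g\in\Gamma}$ in $P$ with
\[
\|w_gw_h-w_{gh}\|_2<\ve,\qquad\|w_g\iota(x)w_g^*-\iota\alpha_g(x)\|_2<\ve\qquad(g,h\in S,\ x\in F).
\]
\end{lem}

\begin{proof}
Put $\eta=\ve/5$.
Choose $Y$ and $\mcal S$ with $\mu(Y(g))>1-\eta^2$ for $g\in S$, and let $\ell$ be as in \eqref{eq:ell}.
By Lemma \ref{enlarge}, the diagonal action on $R\otimes L^\infty(Y)$ extends to an action $\tilde\alpha$ on a factor $P\cong R$.
Let $\iota$ be the inclusion of $R$.

Fix a free ultrafilter $\omega$.
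By (R2), each $\tilde\alpha_g$ is implemented on $P$ by a unitary of $P^\omega$.
Since $\F$ is free, we obtain a homomorphism $U:\F\to\mcal U(P^\omega)$ with
\[
U_f\,a\,U_f^*=\tilde\alpha_{q(f)}(a)\qquad(f\in\F,\ a\in P).
\]
For $f\in q^{-1}(g)$, put $Y(g,f)=\{y\in Y(g):\ell(gy,y)=f\}$, and define
\[
v_g=\sum_{f\in q^{-1}(g)}U_f\,1_{Y(g,f)}\in P^\omega .
\]
The summands have orthogonal initial projections $1_{Y(g,f)}$ and orthogonal final projections $1_{gY(g,f)}$.
So $v_g$ is a partial isometry with $v_g^*v_g=1_{Y(g)}$.

Since $R$ commutes with $L^\infty(Y)$, we have $v_g\iota(x)=\iota\alpha_g(x)v_g$.
By \eqref{eq:ell},
\[
v_gv_h=\sum_{f,f'}U_{ff'}\,1_{h^{-1}Y(g,f)\cap Y(h,f')}=v_{gh}\,1_{Y(h)\cap h^{-1}Y(g)} .
\]
For $g,h\in S$, the set $Y(h)\cap h^{-1}Y(g)$ is contained in $Y(gh)$ and has measure greater than $1-2\eta^2$.

Extend each $v_g$ to a unitary $W_g\in P^\omega$, so that $\|W_g-v_g\|_2^2=1-\mu(Y(g))$.
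For $g,h\in S$ and $x\in F$ we get
\[
\|W_gW_h-W_{gh}\|_2<(2+2\sqrt2)\eta<\ve,\qquad\|W_g\iota(x)W_g^*-\iota\alpha_g(x)\|_2<2\eta<\ve .
\]
Represent each $W_g$ by a sequence of unitaries of $P$.
The required inequalities hold for $\omega$-almost every term.
\end{proof}

\subsection{Realization in an exact action}

The point of the next lemma is that the estimate is uniform on the unit ball.

\begin{lem}\label{realize}
For every finite $S\subset\Gamma$ and every $\ve>0$, there are a finite $S'\subset\Gamma$ and $\ve'>0$ with the following property.
Let $P\cong R$, and let $(w_g)_{g\in\Gamma}$ be unitaries in $P$ with $\|w_gw_h-w_{gh}\|_2<\ve'$ for $g,h\in S'$.
Then there are an action $\beta$ of $\Gamma$ on a factor $\tilde P\cong R$ and an embedding $j:P\to\tilde P$ such that
\begin{equation}\label{eq:realize}
\big\|(\beta_s\otimes\beta_s)(j\otimes j)(a)-(j\otimes j)\big(\Ad(w_s\otimes w_s)(a)\big)\big\|_2<\ve
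\end{equation}
for all $s\in S$ and all $a$ in the unit ball of $P\otimes P$.
\end{lem}

\begin{proof}
Choose $\eta>0$ with $16\eta^2+8\eta<\ve^2$.
Choose $Y$, $\mcal S$ and $\ell$ with $\mu(Y(s))>1-\eta$ for $s\in S$.
Since $\F$ is countable, there is a finite set $L\subset\F$ such that
\[
Y_s=\{y\in Y(s):\ell(sy,y)\in L\}
\]
has measure greater than $1-\eta$ for every $s\in S$.

Given unitaries $(w_g)$, let $\rho:\F\to\mcal U(P)$ be the homomorphism with $\rho(t_g)=w_g$.
Let $S'$ consist of $e$ and the images under $q$ of all subwords of elements of $L$ and of their inverses.
If $\ve'$ is small enough in terms of $\eta$ and the lengths of the words in $L$, the hypothesis on $(w_g)$ and the triangle inequality give
\begin{equation}\label{eq:L}
\|\rho(f)-w_{q(f)}\|_2<\eta\qquad(f\in L).
\end{equation}
This fixes $S'$ and $\ve'$.

The map $c=\rho\circ\ell:\mcal S\to\mcal U(P)$ satisfies $c(z,y)c(y,x)=c(z,x)$ exactly.
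We now co-induce it from $\mcal S$ to the orbit relation.
The number $N\in\{1,2,\dots,\infty\}$ of $\mcal S$-classes in an orbit is constant on each piece of a countable $\Gamma$-invariant partition of $Y$.
We carry out the construction on each piece and take the direct sum, so we may describe it for constant $N$.

Enumerate $\Gamma$.
Put $p_0(y)=y$.
For $0<k<N$, let $p_k(y)$ be the first point $gy$ that is not $\mcal S$-equivalent to any of $p_0(y),\dots,p_{k-1}(y)$.
The maps $p_k$ are Borel, and the points $p_k(y)$ represent each $\mcal S$-class in $\Gamma y$ exactly once.
For $g\in\Gamma$ and $y\in Y$, define a permutation $k\mapsto k'$ of $\{k:0\le k<N\}$ by the condition
\[
(p_{k'}(gy),p_k(y))\in\mcal S .
\]
Let $\Theta(g,y)$ be the automorphism of $P^{\otimes N}$ that sends the $k$th tensor factor to the $k'$th by means of $\Ad c(p_{k'}(gy),p_k(y))$.
Then $\Theta$ is measurable, and $\Theta(gh,y)=\Theta(g,hy)\Theta(h,y)$.
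So
\[
(\beta_gb)(gy)=\Theta(g,y)\big(b(y)\big)
\]
defines an action on the injective algebra $B=L^\infty(Y)\otimes P^{\otimes N}$.
Let $j:P\to B$ send $a$ to the constant function whose value is $a$ in the tensor factor $0$.

If $y\in Y_s$, then $(sy,y)\in\mcal S$.
Hence $\Theta(s,y)$ preserves the tensor factor $0$, and acts on it by $\Ad\rho(\ell(sy,y))$.
By \eqref{eq:L}, this unitary is within $\eta$ of $w_s$.

View the difference in \eqref{eq:realize} as a function on $Y\times Y$.
Its values have $2$-norm at most $4\eta$ on $sY_s\times sY_s$.
They have $2$-norm at most $2$ on the complement, which has measure less than $2\eta$.
The square of the left side of \eqref{eq:realize} is therefore at most $16\eta^2+8\eta<\ve^2$.
Finally, Lemma \ref{enlarge} extends $\beta$ to a factor $\tilde P\supset B$ with $\tilde P\cong R$.
\end{proof}

\begin{prop}\label{dense}
Every set $\mcal F(S,F,\ve)\cap\Act(\Gamma)$ is dense in $\Act(\Gamma)$.
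\end{prop}

\begin{proof}
Both $\mcal F(S,F,\ve)$ and $\mcal U(\alpha;S,F,\ve)$ shrink when we enlarge $S$ and $F$ or decrease $\ve$.
So it suffices to show that these two sets meet, for all $\alpha$, $S$, $F$ and $\ve$.

Take $S'$ and $\ve'$ from Lemma \ref{realize} for $S$ and $\ve/2$.
We may assume that $S\subset S'$ and $\ve'\le\ve/2$.
Lemma \ref{implement}, applied to $\alpha$, $S'$, $F$ and $\ve'$, gives $P$, $\iota$ and $(w_g)$.
Lemma \ref{realize} then gives $\beta$ and $j$.

By (R2), the flip of $P\otimes P$ is a limit of inner automorphisms.
It fixes $w_s\otimes w_s$.
So there is a unitary $v\in P\otimes P$ such that, for $x,y\in F$ and $s\in S$,
\[
\|v(\iota(x)\otimes\iota(y))v^*-\iota(y)\otimes\iota(x)\|_2<\ve,\qquad\|\Ad(w_s\otimes w_s)(v)-v\|_2<\ve/2 .
\]
Put $\iota'=j\circ\iota$ and $v'=(j\otimes j)(v)$.
Applying \eqref{eq:realize} to $a=\iota(x)\otimes1$ and to $a=v$, we obtain
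\[
\|\beta_s\iota'(x)-\iota'\alpha_s(x)\|_2<\ve,\qquad\|(\beta_s\otimes\beta_s)(v')-v'\|_2<\ve .
\]

Let $\theta_n:\tilde P\to R$ be given by Lemma \ref{move} for $\iota'$.
For large $n$, the action $\theta_n\beta\theta_n^{-1}$ lies in $\mcal U(\alpha;S,F,\ve)$ by \eqref{eq:move}.
Since $\theta_n^{-1}(x)\to\iota'(x)$, the unitary $(\theta_n\otimes\theta_n)(v')$ shows that it also lies in $\mcal F(S,F,\ve)$ for large $n$.
\end{proof}

Proposition \ref{dense} and Corollary \ref{unique} together prove Theorem \ref{main}.

\begin{rem}\label{T}
Theorem \ref{main} does not hold for all groups.
Let $G$ have property (T), and suppose that some $g\ne e$ lies in the kernel of every finite dimensional unitary representation.
An infinite simple group with property (T) is an example.
Let $\alpha\in\Act(G)$ have approximately inner flip, given by unitaries $v_n$.

By property (T), the distance from $v_n$ to the invariant vectors of $L^2(R)\otimes L^2(R)$ tends to $0$.
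An invariant vector is a Hilbert--Schmidt intertwiner, so it is supported on the closed span of the finite dimensional subrepresentations.
Thus $(\alpha_g\otimes\id)(v_n)-v_n\to0$.
Applying $\alpha_g\otimes\id$ to $v_n(1\otimes x)v_n^*\to x\otimes1$ gives $\alpha_g(x)=x$.
Hence $\mcal G(G)$ is empty.
We do not know whether such a group can have a comeager class of a different kind.
\end{rem}

\section{Examples}

We now apply Theorem \ref{main} to subfactors and to free products of group categories.

\begin{ex}{\textbf{Bisch--Haagerup subfactors}.}
Suppose that $\Gamma$ is generated by finite subgroups $H$ and $K$ with $H\cap K=\{e\}$.
An outer action $\alpha$ of $\Gamma$ gives an irreducible subfactor $R^{\alpha(H)}\subset R\rtimes_\alpha K$ of index $|H||K|$.
Its standard invariant is amenable exactly when $\Gamma$ is (\cite{BH}).

Cocycle conjugate outer actions give isomorphic subfactors.
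Indeed, let $\varphi\alpha_g\varphi^{-1}=\Ad(u_g)\beta_g$.
By (R3), there is a unitary $z$ with $u_h=z\beta_h(z^*)$ for $h\in H$.
Replacing $\varphi$ by $\Ad(z^*)\varphi$ and $u_g$ by $z^*u_g\beta_g(z)$, we may assume that $u_h=1$ on $H$.
Then $\varphi$ maps $R^{\alpha(H)}$ onto $R^{\beta(H)}$.
It extends to the crossed products by sending the canonical unitary $\lambda_k$ to $u_k\lambda_k$.

Thus for approximately treeable $\Gamma$, a comeager set of actions gives a single subfactor.
At index $6$ this applies to $\Z/2*\Z/3$, and to the triangle groups $\Delta(2,3,n)$ for $n\ge7$, which are virtually surface groups.
For a free product, the generic action can be written down.

\begin{prop}\label{model}
Let $\Gamma=H*K$, with $H$ and $K$ finite and non-trivial.
Let $(Y_n)$ be a sequence of non-empty finite $\Gamma$-sets in which every isomorphism class occurs infinitely often, and let $\pi_{Y}$ denote the permutation representation on $\ell^2(Y)$.
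Then $\gamma=\bigotimes_n\Ad\pi_{Y_n}$ belongs to $\mcal G(\Gamma)$.
\end{prop}

\begin{proof}
The flip of the first $n$ tensor factors is implemented by a $\gamma\otimes\gamma$-invariant unitary.
So $\gamma$ has approximately inner flip.
By Lemma \ref{basic}(2), it remains to show that $\delta\prec\gamma$ for a dense set of actions $\delta$.

Write $R$ as an infinite tensor product of matrix algebras of size $|H||K|$, and let $A_m$ be the product of the first $m$ factors.
By Lemma \ref{move}, every action of $H$ is a limit of outer actions.
By (R3), an outer action is conjugate to the infinite tensor power of the adjoint action of a multiple of the regular representation.
By (R2), the conjugating automorphism is a limit of inner automorphisms, which we may take from $\bigcup_mA_m$.
Hence every action of $H$ is a limit of actions $\Ad W$ with $W:H\to\mcal U(A_m)$.
The same holds for $K$.
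As $\Gamma$ is the free product, the actions $\delta=\Ad W$ with $W:\Gamma\to\mcal U(A_m)$ are dense in $\Act(\Gamma)$.

Fix such a $W$.
We approximate the translation action on $\mcal U(A_m)$ by finite actions, as in \cite{Ke}.
Let $(a_i)$ be a sequence that is equidistributed for the Haar measure of $\mcal U(A_m)$.
For $N$ divisible by $|H||K|$, consider the $H$-set $Y_H=H\times\{1,\dots,N/|H|\}$ and the equivariant map $f_H(h,i)=W_ha_i$.
Define $Y_K$ and $f_K$ in the same way.

As $N\to\infty$, the distributions of $f_H$ and $f_K$ both converge to the Haar measure.
So we can identify $Y_H$ with $Y_K$ in such a way that the average of $\|f_H(y)-f_K(y)\|_2^2$ tends to $0$.
The resulting set $Y$ is a finite $\Gamma$-set.
With $f=f_H$, the average over $Y$ of $\|f(gy)-W_gf(y)\|_2^2$ tends to $0$ for $g\in H\cup K$, and hence for all $g\in\Gamma$.

Let $e_y$ be the projection onto the basis vector $y$.
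The embeddings
\[
\psi:R\to B(\ell^2(Y))\otimes R,\qquad\psi(x)=\sum_{y\in Y}e_y\otimes f(y)^*xf(y),
\]
are then asymptotically equivariant from $\delta$ to $\Ad\pi_Y\otimes\id$.
The latter action occurs as a tensor factor of $\gamma$ beyond any given finite number of the $Y_n$, with the trivial $\Gamma$-sets supplying the copy of $R$.
Thus $\delta\prec\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{subf}]
Let $\alpha^\theta$ be the action of $\Gamma=H*K$ given by $\rho$ and $\theta\sigma\theta^{-1}$.
It depends continuously on $\theta$, so $\Omega=\{\theta:\alpha^\theta\in\mcal G(\Gamma)\}$ is a $G_\delta$ set.
The action $\gamma$ of Proposition \ref{model} is outer, so by (R3) it is conjugate to some $\alpha^\theta$.
Hence $\Omega$ is non-empty.

By Lemma \ref{basic}(1), $\Omega$ is stable under multiplication by inner automorphisms, so it is dense.
For $\theta\in\Omega$ we have $\alpha^\theta\simeq\gamma$ by Corollary \ref{unique}, and the corresponding subfactors are isomorphic.
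\end{proof}

The generic composition also sees the whole weight zero part of the annular representation category.
By \cite{GJR}, this part of the annular category of $\Hilb(H)*\Hilb(K)$ is $Rep(C^*(H)*C^*(K))=Rep(H*K)$.
Any separable representation $\pi$ of $H*K$ is contained in the Koopman representation of an action on $R$, namely the action on the Clifford algebra of the real Hilbert space underlying $\pi^{\oplus\infty}$.
By universality, $\pi$ is contained in the representation of $\gamma$ on $L^2(R'\cap R^\omega)$.
\end{ex}

\begin{ex}{\textbf{Diagonal subfactors}.}
For the free group on $n$ generators, $\Act(\Gamma)=\Aut(R)^n$.
Theorem \ref{main} then says that the tuples $(\theta_1,\dots,\theta_n)$ in a comeager set are all simultaneously conjugate in $\Out(R)$.
For $n=1$ this follows from Connes' classification of aperiodic automorphisms (\cite{C1}).
In particular, the diagonal subfactors
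\[
\{x\oplus\theta_1(x)\oplus\dots\oplus\theta_n(x):x\in R\}\subset M_{n+1}(R)
\]
are isomorphic for generic $(\theta_1,\dots,\theta_n)$.
\end{ex}

\begin{ex}{\textbf{Group categories with associators}.}
A $G$-kernel generates a category of invertible bimodules whose associator is the obstruction of the kernel.
If the obstruction is non-trivial, the kernel is not conjugate to its tensor square, and it does not come from an action.
Generic uniqueness holds nevertheless.

\begin{prop}\label{kernels}
Let $G$ and $H$ be countable amenable groups, let $\kappa_1$ be a $G$-kernel, and let $\kappa_2$ be an $H$-kernel.
For $\theta\in\Aut(R)$, let $\kappa^\theta:G*H\to\Out(R)$ be the homomorphism given by $\kappa_1$ and $\theta\kappa_2\theta^{-1}$.
For $\theta$ in a dense $G_\delta$ set, the $\kappa^\theta$ are injective and are all conjugate in $\Out(R)$.
\end{prop}

\begin{proof}
Put $\Gamma=G*H$ and $Q=G\times H$.
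Let $\nu=\kappa_1\otimes\kappa_2$, a $Q$-kernel on $R\otimes R$, and let $\bar\nu$ be its opposite.
We regard both as homomorphisms defined on $\Gamma$.

The kernels $\kappa_1\otimes\bar\nu|_G$ and $\kappa_2\otimes\bar\nu|_H$ have trivial obstruction.
By (R4) they lift to actions $\sigma_1$ and $\sigma_2$.
Let $\sigma^\theta$ be the action of $\Gamma$ given by $\sigma_1$ and $(\theta\otimes\id)\sigma_2(\theta\otimes\id)^{-1}$.
It lifts $\kappa^\theta\otimes\bar\nu$ and depends continuously on $\theta$.

By Lemma \ref{basic}(1), the two properties of Section 3 make sense for homomorphisms into $\Out(R)$.
Let $\Omega$ be the set of $\theta$ for which $\kappa^\theta$ is universal and $\sigma^\theta$ has approximately inner flip.
Fixed lifts of $\kappa_1$ and $\kappa_2$ give lifts of $\kappa^\theta$ that are continuous in $\theta$, so $\Omega$ is a $G_\delta$ set.
It is stable under multiplication by inner automorphisms.
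It is therefore dense if it is non-empty.

Take $\gamma\in\mcal G(\Gamma)$.
The restrictions of $\nu\otimes\gamma$ to $G$ and $H$ are kernels with the obstructions of $\kappa_1$ and $\kappa_2$.
By (R4), $\nu\otimes\gamma$ is conjugate to some $\kappa^\theta$, and it is universal because $\gamma$ is.
The $Q$-kernel $\nu\otimes\bar\nu$ lifts to an outer action of $Q$.
By (R4) this action is cocycle conjugate to a member of $\mcal G(Q)$, so it has approximately inner flip.
The same then holds for its tensor product with $\gamma$.
Thus $\theta\in\Omega$.

Finally, let $\theta,\theta'\in\Omega$.
Proposition \ref{absorb}, applied to a lift of $\kappa^\theta$ and to the action $\sigma^{\theta'}$, shows that $\kappa^\theta$ is conjugate to $\kappa^\theta\otimes\kappa^{\theta'}\otimes\bar\nu$.
By symmetry, so is $\kappa^{\theta'}$.
Injectivity follows from Lemma \ref{basic}(4).
\end{proof}
\end{ex}

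\begin{thebibliography}{BHI}

\bibitem[A]{A} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013).

\bibitem[BBM]{BBM} I. Ben Yaacov, A. Berenstein and J. Melleray, \emph{Polish topometric groups}, Trans. Amer. Math. Soc. 365 (2013).

\bibitem[BHI]{BHI} A. Berenstein, C. W. Henson and T. Ibarluc\'ia, \emph{Existentially closed measure-preserving actions of free groups}, Fund. Math. 264 (2024).

\bibitem[BH]{BH} D. Bisch and U. Haagerup, \emph{Composition of subfactors: new examples of infinite depth subfactors}, Ann. Sci. \'Ecole Norm. Sup. 29 (1996).

\bibitem[BJ]{BJ} D. Bisch and V. F. R. Jones, \emph{Algebras associated to intermediate subfactors}, Invent. Math. 128 (1997).

\bibitem[BN]{BN} D. Bisch and R. Nicoara, \emph{Nonisomorphic hyperfinite subfactors with the same Jones index and $A_\infty$ principal graphs}, arXiv:2612.45099.

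\bibitem[BNP]{BNP} D. Bisch, R. Nicoara and S. Popa, \emph{Continuous families of hyperfinite subfactors with the same standard invariant}, Internat. J. Math. 18 (2007).

\bibitem[BV]{BV} A. Brothier and S. Vaes, \emph{Families of hyperfinite subfactors with the same standard invariant and prescribed fundamental group}, J. Noncommut. Geom. 9 (2015).

\bibitem[C1]{C1} A. Connes, \emph{Outer conjugacy classes of automorphisms of factors}, Ann. Sci. \'Ecole Norm. Sup. 8 (1975).

\bibitem[C2]{C2} A. Connes, \emph{Classification of injective factors}, Ann. of Math. 104 (1976).

\bibitem[E]{E} I. Epstein, \emph{Orbit inequivalent actions of non-amenable groups}, arXiv:0707.4215.

\bibitem[GJR]{GJR} S. K. Ghosh, C. Jones and B. M. Reddy, \emph{Annular representations of free product categories}, arXiv:1803.06817.

\bibitem[J1]{J1} V. F. R. Jones, \emph{Actions of finite groups on the hyperfinite type $\mathrm{II}_1$ factor}, Mem. Amer. Math. Soc. 237 (1980).

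\bibitem[J2]{J2} V. F. R. Jones, \emph{A converse to Ocneanu's theorem}, J. Operator Theory 10 (1983).

\bibitem[Ke]{Ke} A. S. Kechris, \emph{Weak containment in the space of actions of a free group}, Israel J. Math. 189 (2012).

\bibitem[KLP]{KLP} D. Kerr, H. Li and M. Pichot, \emph{Turbulence, representations, and trace-preserving actions}, Proc. Lond. Math. Soc. 100 (2010).

\bibitem[Ko]{Ko} D. H. Kochloukova, \emph{On subdirect products of type $FP_m$ of limit groups}, J. Group Theory 13 (2010).

\bibitem[O]{O} A. Ocneanu, \emph{Actions of discrete amenable groups on von Neumann algebras}, Lecture Notes in Math. 1138, Springer, 1985.

\bibitem[OW]{OW} D. Ornstein and B. Weiss, \emph{Ergodic theory of amenable group actions I: the Rohlin lemma}, Bull. Amer. Math. Soc. 2 (1980).

\bibitem[P1]{P1} S. Popa, \emph{Classification of amenable subfactors of type II}, Acta Math. 172 (1994).

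\bibitem[P2]{P2} S. Popa, \emph{$W^*$-representations of subfactors and restrictions on the Jones index}, Enseign. Math. 69 (2023).

\bibitem[Sz]{Sz} G. Szab\'o, \emph{Strongly self-absorbing C*-dynamical systems}, Trans. Amer. Math. Soc. 370 (2018).

\bibitem[SW]{SW} G. Szab\'o and L. Wouters, \emph{Dynamical McDuff-type properties for group actions on von Neumann algebras}, J. Inst. Math. Jussieu 23 (2024).

\bibitem[TW]{TW} A. S. Toms and W. Winter, \emph{Strongly self-absorbing C*-algebras}, Trans. Amer. Math. Soc. 359 (2007).

\bibitem[V]{V} S. Vaes, \emph{Factors of type $\mathrm{II}_1$ without non-trivial finite index subfactors}, Trans. Amer. Math. Soc. 361 (2009).

\bibitem[W]{W} D. T. Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Stud. 209, Princeton Univ. Press, 2021.

\end{thebibliography}

\end{document}
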